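\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\nin}{\par\noindent}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\C}{{\mathbf C}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\QQ}{\overline{\mathbf Q}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\Hdg}{{\rm Hdg}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\begin{document}
\title{Fields of definition of isolated Hodge loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
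\begin{abstract}
Consider a polarizable variation of Hodge structure of level two on a variety defined over an algebraically closed field $k\subset\C$. We prove that the locus of the Hodge classes of a fiber is defined over $k$ as soon as two of them impose independent conditions. The locus may be a point. For the Hodge numbers $(2,4,2)$, triality extends the method to Hodge tensors. We apply this to a family of elliptic surfaces of geometric genus two. For each imaginary quadratic field, the family contains a dense set of isolated members with multiplication by that field. These surfaces are defined over $\QQ$, and the multiplication is an absolute Hodge class.
\end{abstract}
\maketitle
\centerline{\bf Introduction}
\bs\nin
Fix an algebraically closed field $k\subset\C$ of finite transcendence degree, a smooth irreducible quasi-projective variety $X$ defined over $k$, and a polarized variation of $\Z$-Hodge structure $(\HH,Q)$ of weight 0 on $X$. Let $\Lambda$ be a set of Hodge classes, or of Hodge tensors, of a fiber $\HH_x$. We write $Z(\Lambda)$ for the germ at $x$ of the set where the flat extensions of all members of $\Lambda$ are Hodge. By \cite{CDK}, each irreducible component of $Z(\Lambda)$ is a branch of an irreducible closed algebraic subvariety of $X$. We call these subvarieties the {\it Hodge loci of $\Lambda$}. The Hodge loci of sets of tensors are the {\it special subvarieties}. When $\HH$ comes from a family of varieties defined over $k$, the Hodge conjecture predicts that they are all defined over $k$.
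\sk
Three general criteria are known. Voisin \cite{Vo} treats the loci on which the constant part of $\HH$ has type $(0,0)$. Saito and Schnell \cite{SS} treat those which contain a $k$-point. Klingler, Otwinowska and Urbanik \cite{KOU} treat the weakly non-factor ones, see also \cite{Kr}. None of these criteria shows that an isolated point is a $k$-point, and it is proved in \cite{KOU} that the whole problem reduces to this case. To our knowledge, the special points known to be algebraic are those accounted for by algebraic cycles or by Shimura varieties. (The recent work \cite{BBU} goes in the other direction: it produces algebraic points which are not special.) Here we prove the algebraicity of special points by a method that uses neither.
\sk
We say that $\HH$ has {\it level two} if its only Hodge types are $(1,-1)$, $(0,0)$, $(-1,1)$, and we then denote the Hodge numbers by $(p,q,p)$. One Hodge class imposes at most $p$ conditions. We call $\HH$ {\it geometric} if $\HH_{\Q}$ is the image of an algebraic idempotent on $R^{2m}f_*\Q(m)$ for a smooth projective morphism $f:\Y\to X$.
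\ms\nin
{\bf Theorem~1.} {\it Let $\HH$ have level two, and let $\Lambda$ be the space of all Hodge classes of $\HH_x$. Suppose that $Z(\alpha,\beta)$ has codimension $2p$ for some $\alpha,\beta\in\Lambda$. Then the Hodge loci of $\Lambda$ are defined over $k$. In particular, $x$ is a $k$-point if $Z(\Lambda)=\{x\}$. If $\HH$ is geometric, their conjugates under ${\rm Aut}(\C)$ are Hodge loci of the conjugate families.}
\ms
Nothing is assumed about the monodromy, and $Z(\Lambda)$ need not have the expected dimension. When $x$ is a $k$-point, the criterion of \cite{SS} applies in turn to the other Hodge loci through $x$.
\sk
Suppose that the period map has discrete fibers. Following \cite{BKU}, a special subvariety is {\it typical} if its codimension in $X$ equals the codimension of its Mumford--Tate domain in that of $X$.
\ms\nin
{\bf Corollary~1.} {\it Let $\HH$ have level two and generic Mumford--Tate group $\SO(Q)$. Suppose that the period map has discrete fibers and that $\dim X>p\ges3$. Then every typical special subvariety, of any dimension, is defined over $k$.}
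\ms
The Zilber--Pink conjecture of \cite{BKU} asserts that all other special subvarieties lie in one proper closed subset of $X$.
\sk
For $p=2$ there are typical special points of another kind. A {\it balanced multiplication} on $\HH_x$ is a $Q$-skew rational Hodge endomorphism $J$ such that $J^2=-\delta$ with $\delta\in\Q_{>0}$, and such that $J$ has trace zero on $\HH_x^{1,-1}$. If $\HH_x\subset H^2(Y)(1)$ for a surface $Y$, then $J$ is a Hodge class of degree four on $Y\times Y$, and the Lefschetz $(1,1)$ theorem does not apply to it.
\sk
Assume that $\dim X=4$ and that the Hodge numbers are $(2,4,2)$. For $\omega\in\HH_x^{1,-1}$, the Kodaira--Spencer map gives a linear map $T_xX\to\HH_x^{0,0}$. Its determinant is a binary quartic form in $\omega$. We call $x$ {\it regular} if this form has exactly four zeros in $\PP(\HH_x^{1,-1})$. This is an open condition. We call $\HH_x$ {\it non-classical} if the Lie algebra $\m$ of its Mumford--Tate group satisfies $\m^{-1,1}\ne0$ and $\m^{-2,2}\ne0$. Hodge structures coming from abelian varieties or Shimura data have $\m^{-2,2}=0$.
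\ms\nin
{\bf Theorem~2.} {\it Let $\dim X=4$, let $\HH$ have Hodge numbers $(2,4,2)$, and suppose that $Q$ is hyperbolic over $\Q$. Let $x$ be a regular point.
\sk\nin
{\rm (i)} The Hodge loci of any balanced multiplication on $\HH_x$ are defined over $k$.
\sk\nin
{\rm (ii)} If $\HH_x$ is non-classical, the Hodge loci of the set of all its Hodge tensors are defined over $k$.
\sk\nin
{\rm (iii)} For every $\delta\in\Q_{>0}$ there are points $y$ arbitrarily close to $x$ with a balanced multiplication $J$ on $\HH_y$ such that $J^2=-\delta$ and $Z(J)=\{y\}$.}
\ms
Thus every non-classical special subvariety which meets the regular set is defined over $k$, whether it is typical or not. For families of surfaces we can also control the classes themselves. As in \cite{SS}, we use ``absolute Hodge" in the de Rham sense. Motivated classes in the sense of Andr\'e \cite{An2} are absolute Hodge also in the stronger adelic sense.
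\ms\nin
{\bf Theorem~3.} {\it In the situation of Theorem~$2$, let $\HH_{\Q}$ be the orthogonal complement of a local system of divisor classes in $R^2f_*\Q(1)$, where $f$ is a smooth projective family of surfaces. Suppose that $\det\HH_x$ is spanned by a motivated class.
\sk\nin
{\rm (i)} Every balanced multiplication $J$ on $\HH_x$ is absolute Hodge. It is motivated if $\dim Z(J)<2$.
\sk\nin
{\rm (ii)} Let $\HH_x$ be non-classical. Then its Hodge endomorphisms are absolute Hodge. If $\dim Z(J)<2$ for every balanced multiplication $J$ on $\HH_x$, then all its Hodge tensors are motivated.}
\ms
The hypotheses hold for the following explicit family. Let $X\subset\C^4$ be the set of rational functions
$$R(t)=c_0+c_1t+\frac{c_2}{t}+\frac{c_3}{t-1},\qquad c_1c_2c_3\ne0,$$
which have four distinct critical points and do not have $\pm2$ as critical values. Let $Y_R$ be the minimal elliptic surface with equation $y^2=x^3-3x+R(t)$. It has geometric genus two. Let $\HH_R\subset H^2(Y_R,\Z)(1)$ be the orthogonal complement of the zero section and the components of the fibers.
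\ms\nin
{\bf Corollary~2.} {\it For every $\delta\in\Q_{>0}$, the isolated points of the loci of balanced multiplications with $J^2=-\delta$ are dense in $X$. At each such point the coefficients of $R$ are algebraic numbers, and $J$ is motivated. Moreover, for every $R\in X$ such that $\HH_R$ is non-classical, all Hodge classes on $Y_R\times Y_R$ are absolute Hodge, and the Hodge loci of the set of all Hodge tensors of $\HH_R$ are defined over $\QQ$.}
\ms
These results fall short of the general conjecture, which remains open. We also do not prove that $J$ is the class of an algebraic cycle. The limits of the method are described in Remarks~(4.3).
\sk
The idea of the proofs is to write a point as an intersection of positive-dimensional Hodge loci to which Voisin's criterion applies. For a balanced multiplication, $\HH$ itself supplies no such loci. They are found in the two half-spin variations of $\HH$. These are built as in the Kuga--Satake construction \cite{De2}, and they again have Hodge numbers $(2,4,2)$. A balanced multiplication becomes a pair of Hodge classes in one of them. We need no geometric realization of the half-spin variations, because the spread argument of \cite{SS} and \cite{KOU} works for abstract variations.
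\sk
Section~1 collects the facts on fixed parts, spreads and motives. Section~2 proves Theorem~1 and Corollary~1. Section~3 is about triality and proves Theorem~2. Section~4 proves Theorem~3 and Corollary~2.
\sk\nin
{\bf Conventions.} Hodge classes have rational coefficients. Density refers to the classical topology unless stated otherwise. For a Hodge structure $W$ of weight 0 we write $W^j:=W^{j,-j}$. The {\it grading element} is the endomorphism $A$ acting by $j$ on $W^j$. The Lie algebra of the Mumford--Tate group is the smallest algebraic Lie algebra over $\Q$ whose complexification contains $A$. We identify $\so(W)$ with $\bigwedge^2W$ by $(a\wedge b)v=Q(b,v)a-Q(a,v)b$.
\bs\bs
\vbox{\centerline{\bf 1. Preliminaries}
\bs\nin
Here $\HH$ is any polarized variation of weight 0 on $X$.}
\ms\nin
{\bf 1.1.~Level structure.} Every finite \'etale cover of $X$ is defined over $k$, see \cite[(1.2)]{SS}, and our assertions can be checked on such a cover. So we always assume that the monodromy is trivial modulo 3. A vector with finite orbit under a subgroup of the monodromy group is then fixed by that subgroup. Indeed, the subgroup acts on the saturated lattice spanned by the orbit through a finite group which is trivial modulo 3, and such a group is trivial by Minkowski's lemma.
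\ms\nin
{\bf 1.2.~The fixed part along a branch.} Let $B$ be a branch at $x$ of an irreducible closed subvariety $Z\subset X$. We trivialize the local system near $x$, and choose a representative of $B$ for which $B\cap Z^{\rm sm}$ is connected. The monodromy group of $Z^{\rm sm}$, with base point in this set, is then a subgroup $\Gamma_B\subset{\rm GL}(\HH_{\Q,x})$. Let $\hh_B$ be the Lie algebra of its Zariski closure, and put
$$I_B:=(\HH_{\Q,x})^{\Gamma_B}=(\HH_{\Q,x})^{\hh_B}.$$
The second equality follows from (1.1). The group $\Gamma_B$ is also the monodromy group of a desingularization of $Z$, at a suitable point over $x$. The theorem of the fixed part \cite[(7.22)]{Sch} therefore gives:
\ms\nin
(1.2.1)\quad For every $y\in B$, the space $I_B$ is a Hodge substructure of $\HH_y$, and its Hodge decomposition does not depend on $y$.
\ms
Suppose that $B$ is an irreducible component of $Z(\alpha)$ for a Hodge class $\alpha$. Then $\alpha\in I_B$. In fact, by analytic continuation the orbit $\Gamma_B\alpha$ consists of Hodge classes. They lie in one lattice and have the same norm, so they are finite in number, and (1.1) applies.
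\sk
In the geometric case the next statement is \cite[Theorem~0.6]{Vo}. We prove it for abstract variations by the method of \cite{SS} and \cite{KOU}.
\ms\nin
{\bf Proposition~1.3.} {\it Let $B$ be an irreducible component of $Z(\alpha)$, and let $Z$ be the corresponding Hodge locus. If $I_B$ has type $(0,0)$, then $Z$ is defined over $k$.}
\ms\nin
{\it Proof.} Choose an irreducible variety $P$ over $k$, a $k$-generic point $t_0\in P$, and a locally closed subvariety $\ZZ\subset X\times P$ defined over $k$ whose fiber over $t_0$ is $Z^{\rm sm}$. After shrinking $P$ over $k$, we may assume that $P$ is smooth, and that $\ZZ\to P$ is smooth, has connected fibers, and admits a relative normal crossing compactification. It is then a topological fiber bundle, and $\ZZ$ is irreducible.
\sk
Let $U$ be a ball around $t_0$. The space $I_B$ extends to a constant local subsystem $I$ of the pull-back of $\HH_{\Q}$ to $\ZZ_U$, and $I$ restricts to the fixed part on every fiber. So each stalk of $I$ is a Hodge substructure. Its Hodge numbers are the ranks of continuously varying projectors, hence are constant. Thus $I$ has type $(0,0)$ on all of $\ZZ_U$, and so does its section $\alpha$.
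\sk
Take a point $z\in B\cap Z^{\rm sm}$ lying on no other component of $Z(\alpha)$. Near $z$, the set where $\alpha$ is Hodge equals $Z$. Hence a neighborhood of $(z,t_0)$ in $\ZZ$ projects into $Z$, and by irreducibility so does $\ZZ$. It follows that $Z$ is the closure of the projection of $\ZZ$, which is defined over $k$. This proves Proposition~(1.3).
\ms\nin
{\bf Lemma~1.4.} {\it Let $B_1,\dots,B_r$ be branches at $x$ of subvarieties $Z_1,\dots,Z_r$ defined over $k$. Then every irreducible component of $\bigcap_iB_i$ is a branch of a subvariety defined over $k$.}
\ms\nin
{\it Proof.} The branch $B_i$ is the image of the germ of the normalization $Z_i^{\nu}$ at a point $z_i$. The fiber product $N$ of the $Z_i^{\nu}$ over $X$ is defined over $k$ and finite over $X$. Its germ at $(z_1,\dots,z_r)$ has image $\bigcap_iB_i$. So each component of $\bigcap_iB_i$ is a branch of the image of an irreducible component of $N$. These components are defined over $k$, since $k$ is algebraically closed. This proves Lemma~(1.4).
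\ms\nin
{\bf 1.5.~Motives.} We use Andr\'e's semisimple Tannakian category of motives over $\C$, see \cite{An2}. A motive with Betti realization $V$ has a motivic Galois group $G\subset{\rm GL}(V)$. A rational tensor is motivated if and only if $G$ fixes it, and a rational subspace of a tensor space is a submotive if and only if $G$ preserves it. Hodge classes on abelian varieties are motivated \cite[Th.~0.6.2]{An2}. In a smooth projective family over a smooth connected base, a monodromy invariant class which is motivated on one fiber is motivated on all fibers \cite[Th.~0.5]{An2}.
\sk
Let $\HH$ be geometric, and let $G_x$ be the motivic Galois group of $\HH_x$. For every branch $B$ as in (1.2), we have:
\ms\nin
(1.5.1)\quad $I_B$ is a submotive of $\HH_x$, and $G_x$ normalizes $\hh_B$.
\ms\nin
Indeed, by the global invariant cycle theorem \cite[4.1.1]{De1}, the $\Gamma_B$-invariants in the cohomology of a power of the fiber are the image of the cohomology of a smooth projective variety. So the $\Gamma_B$-invariants in each tensor space of $\HH_x$ form a submotive. The Zariski closure of $\Gamma_B$ is reductive \cite[4.2.6]{De1}, and is therefore the pointwise stabilizer of these invariants. Hence $G_x$ normalizes it.
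\sk
Suppose also that $Q$ is motivated. We will use the following fact.
\ms\nin
(1.5.2)\quad A Hodge tensor $t$ which spans a submotive is absolute Hodge.
\ms\nin
To see this, let $\sigma\in{\rm Aut}(\C)$, and let $t'$ be a rational generator of the conjugate submotive. It has type $(0,0)$. We have $\sigma t=\lambda t'$ in de Rham cohomology and $\sigma t=\lambda_{\ell}t'$ in $\ell$-adic cohomology, with $\lambda\in\C$ and $\lambda_{\ell}\in\Q_{\ell}$. All these scalars have the same square $Q(t,t)/Q(t',t')\in\Q$. A rational number which is a square in every $\Q_{\ell}$ is a square in $\Q$. So $\lambda\in\Q$.
\bs\bs
\vbox{\centerline{\bf 2. Proofs of Theorem 1 and Corollary 1}
\bs\nin
Throughout this section $\HH$ has level two. A rational vector $\beta$ is then Hodge at $y$ if and only if $Q(\beta,F^1_y)=0$, and this is a system of $p$ holomorphic equations.}
\ms\nin
{\bf 2.1.~Proof of Theorem~1.} We first show that $I_B$ has type $(0,0)$ for every component $B$ of $Z(\alpha)$. Otherwise (1.2.1) gives a vector $\omega\ne0$ in $I_B\otimes\C$ which lies in $F^1_y$ for all $y\in B$. The number $Q(\beta,\omega)$ does not depend on $y$, and it is zero because $\beta$ is Hodge at $x$. So on $B$ the condition $Q(\beta,F^1_y)=0$ consists of only $p-1$ equations. Since $B$ has codimension at most $p$, the germ $Z(\alpha,\beta)$ has codimension at most $2p-1$. This contradicts the hypothesis.
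\sk
We next vary $\alpha$. Consider the analytic set of pairs $(y,\alpha')$ with $y$ near $x$ and $\alpha'\in\Lambda\otimes\C$, defined by $\alpha',\beta\in F^0_y$. It contains $\{x\}\times(\Lambda\otimes\C)$. The local fiber dimension of its projection to $\Lambda\otimes\C$ is upper semicontinuous. Hence $Z(\alpha',\beta)$ has codimension $2p$ for all $\alpha'\in\Lambda$ close to $\alpha$. We can choose a basis $\alpha_1,\dots,\alpha_r$ of $\Lambda$ among these vectors.
\sk
By the first step and Proposition~(1.3), all Hodge loci of each $\alpha_i$ are defined over $k$. As $Z(\Lambda)=\bigcap_iZ(\alpha_i)$, the first assertion follows from Lemma~(1.4).
\sk
Now let $\HH$ be geometric, and choose a component $B_i$ of each $Z(\alpha_i)$. We have $\alpha_i\in I_{B_i}\subset\Lambda$. So $\Lambda=\sum_iI_{B_i}$ is a submotive by (1.5.1). For $\sigma\in{\rm Aut}(\C)$, the conjugate submotive $\Lambda^{\sigma}$ has the same Hodge numbers, and thus consists of Hodge classes. The formal germ of $Z(\Lambda)$ is defined by requiring the horizontal extension of $\Lambda\otimes\C$ to lie in $F^0$. This condition involves only the algebraic connection and the Hodge filtration. So $\sigma$ carries this formal germ to that of $Z(\Lambda^{\sigma})$, and the Hodge loci of $\Lambda$ to those of $\Lambda^{\sigma}$. Theorem~1 follows.
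\ms\nin
{\bf 2.2.~Proof of Corollary~1.} Let $Z\ne X$ be a typical special subvariety. Choose a Hodge generic point $x\in Z$ near which $Z$ is the whole locus of the Hodge tensors of $\HH_x$. Put $V=\HH_{\Q,x}$ and $\g=\so(V)$, and let $\m\subset\g$ be the Lie algebra of the Mumford--Tate group. We use two known facts. Typicality implies $\m^j=\g^j$ for $|j|\ges2$, see \cite[\S7]{BKU}. A horizontal submanifold of the period domain has dimension at most $pq/2$ when $p\ges2$, see \cite{Ca}.
\sk
Write $V_{\R}=W\oplus V^0_{\R}$ with $W_{\C}=V^1\oplus V^{-1}$. The spaces $\g^{\pm2}=\bigwedge^2V^{\pm1}$ generate an ideal of $\so(W_{\C})$, and this algebra is simple since $p\ges3$. So $\so(W)\subset\m_{\R}$. The decomposition
$$\g_{\R}=\so(W)\oplus(W\otimes V^0_{\R})\oplus\so(V^0_{\R})$$
is the isotypic decomposition under $\so(W)$. Hence $\m_{\R}$ meets the middle term in $W\otimes U$ for some subspace $U\subset V^0_{\R}$. Let $U'$ be the orthogonal complement of $U$ in $V^0_{\R}$, and $r=\dim U'$. Then $\m_{\R}=\so(W\oplus U)\oplus\m'$ with $\m'\subset\so(U')$, and typicality gives
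$$pr={\rm codim}\,Z\les\dim X\les pq/2.\leqno(2.2.1)$$
\sk
Suppose that the simple ideal $\so(W\oplus U)_{\C}$ of $\m_{\C}$ has a Galois conjugate different from itself. This conjugate lies in $\so(U')_{\C}$, which forces $r\ges2p+(q-r)$ and contradicts (2.2.1). So the ideal is defined over $\Q$. It contains the grading element, hence equals $\m_{\C}$. Therefore $U'$ is spanned by the space $\Lambda$ of Hodge classes of $V$, and $Z$ is the Hodge locus of $\Lambda$.
\sk
Suppose $r\ges2$. For independent $\alpha,\beta\in\Lambda$, the germ $Z(\Lambda)$ is cut out of $Z(\alpha,\beta)$ by $p(r-2)$ equations. So $Z(\alpha,\beta)$ has codimension $2p$, and Theorem~1 applies.
\sk
Suppose $r=1$. Then $\dim Z>0$, so the monodromy on $Z$ is infinite. Its Lie algebra is an ideal of $\m$ by \cite[Theorem~1]{An1}, and $\m$ is simple. So the fixed part on $Z$ is $\Lambda$, and Proposition~(1.3) applies. This proves Corollary~1.
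\bs\bs
\vbox{\centerline{\bf 3. Triality and the proof of Theorem 2}
\bs\nin
We now work under the hypotheses of Theorem~2. Put $V=\HH_{\Q,x}$, $\g=\so(V)$ and $T=T_xX$. For spinors and triality we refer to \cite[\S20]{FH}.}
\ms\nin
{\bf 3.1.~The half-spin variations.} Since $Q$ is hyperbolic, the group $\Spin(V)$ is split. So its half-spin representations $S_+$ and $S_-$ are defined over $\Q$. Each has dimension 8 and carries an invariant hyperbolic quadratic form, again denoted by $Q$. For each $W\in\{V,S_+,S_-\}$ the action identifies $\g$ with $\so(W)$. Over $\C$, the automorphisms of $\Spin(V)$ induce all permutations of these three representations.
\sk
Fix lattices in $S_{\pm}$, and a torsion-free arithmetic subgroup of $\Spin(V)(\Q)$ which preserves them and $\HH_{\Z,x}$, and acts trivially modulo 3. It maps isomorphically onto an arithmetic subgroup of $\SO(V)$, see \cite[8.9]{Bo}. After passing to a finite \'etale cover of $X$, the monodromy lies in this image. Then $S_{\pm}$ define local systems of lattices satisfying (1.1).
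\sk
At each point the Hodge structure is given by a homomorphism $h:U(1)\to\SO(V_{\R})$, with $h(z)$ acting by $z^{2j}$ on $V^j$. It is the square of a homomorphism, so it lifts to the spin group and defines Hodge structures on $S_{\pm}$. In the usual coordinates on a Cartan subalgebra, the grading element is $(1,1,0,0)$ and the spin weights are $\frac12(\pm1,\pm1,\pm1,\pm1)$. So $S_+$ and $S_-$ have Hodge numbers $(2,4,2)$.
\sk
The Hodge filtrations of the three representations are attached to the same parabolic subalgebra of $\g_{\C}$. Thus they all vary holomorphically and satisfy Griffiths transversality. Conjugation by $h(i)$ is a Cartan involution. The Hermitian form $Q(u,h(i)\bar v)$ on $S_{\pm}\otimes\C$ is invariant under the associated compact real form, and is therefore definite by irreducibility. So, after adjusting the sign of $Q$, we obtain two polarized variations of $\Z$-Hodge structure.
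\sk
The differential of the period map sends $T$ onto an abelian subspace of $\g^{-1}$. Its action on each $W$ is the Kodaira--Spencer map of the corresponding variation, and we write it as $(u,w)\mapsto uw$. We say that $W$ is regular if $x$ is a regular point for this variation. In that case $T\to\g^{-1}$ is injective.
\ms\nin
{\bf Lemma~3.2.} {\it The representation $W$ is regular if and only if there are a basis $u_1,\dots,u_4$ of $T$, an orthonormal basis $w_1,\dots,w_4$ of $W^0$, and pairwise independent vectors $f_1,\dots,f_4\in W^{-1}$ such that $u_i=f_i\wedge w_i$.}
\ms\nin
{\it Proof.} Given such data, we have $u_i\omega=-Q(f_i,\omega)w_i$ for $\omega\in W^1$. So the quartic is $\prod_iQ(f_i,\omega)$, which has four distinct zeros.
\sk
Conversely, let $[\omega_1],\dots,[\omega_4]$ be the zeros, and choose $u_i\ne0$ with $u_i\omega_i=0$. The $u_i$ form a basis of $T$, because they are eigenvectors of a nonsingular pencil for distinct eigenvalues. We have $\g^{-1}=W^{-1}\wedge W^0$. Hence $u_i=f_i\wedge w_i$, where $f_i\in W^{-1}$ spans the line orthogonal to $\omega_i$. The $w_i$ form a basis of $W^0$, since the quartic is not zero. Finally,
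$$0=[u_i,u_j]=-Q(w_i,w_j)\,f_i\wedge f_j.\leqno(3.2.1)$$
So this basis is orthogonal, and we can normalize it. This proves Lemma~(3.2).
\ms\nin
{\bf Proposition~3.3.} {\it The representations $S_+$ and $S_-$ are regular.}
\ms\nin
{\it Proof.} Apply Lemma~(3.2) to $V$. After rescaling the $u_i$, there is a basis $f,f'$ of $V^{-1}$ with $f_i=f+t_if'$ for distinct numbers $t_i$. An element $u=\sum_ic_iu_i$ then takes the form
$$u=f\wedge w+f'\wedge w',\qquad w=\sum_ic_iw_i,\quad w'=\sum_ic_it_iw_i.$$
Let $\Delta=\Delta_+\oplus\Delta_-$ be the spin module of $V^0$. The spin module of $V_{\C}$ is $\bigwedge^{\bullet}V^{-1}\otimes\Delta$. With suitable labels we have $S_{\pm}^1=\Delta_{\pm}$ and $S_{\pm}^0=V^{-1}\otimes\Delta_{\mp}$. Up to a nonzero constant, $u$ sends $a\in\Delta_{\pm}$ to $f\otimes wa+f'\otimes w'a$. So $ua=0$ if and only if $wa=w'a=0$.
\sk
The annihilator in $V^0$ of a nonzero $a\in\Delta_{\pm}$ is an isotropic plane. This identifies $\PP(\Delta_+)$ and $\PP(\Delta_-)$ with the two families of isotropic planes. The span of $w,w'$ is isotropic exactly when
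$$\sum_ic_i^2=\sum_it_ic_i^2=\sum_it_i^2c_i^2=0,$$
that is, when the $c_i^2$ are proportional to the numbers $\prod_{j\ne i}(t_i-t_j)^{-1}$. This gives eight points of $\PP(T)$. At each of them all $c_i$ are nonzero, so $w,w'$ span a plane. Changing the sign of one $c_i$ moves this plane by a reflection of $V^0$, hence into the other family.
\sk
So for each sign there are exactly four points $[u]\in\PP(T)$ which kill a nonzero vector of $S^1_{\pm}$, and each kills exactly one line. These four lines are distinct, since otherwise a whole line of $\PP(T)$ would kill one vector. They are the zeros of the quartic, and Proposition~(3.3) follows.
\ms
Fix data as in Lemma~(3.2) for each $W\in\{V,S_+,S_-\}$. The {\it support} of $s=\sum_is_iw_i\in W^0$ is the set of indices $i$ with $s_i\ne0$. For a Hodge class $s\in W$ and a component $B$ of $Z(s)$, the fixed part $I_B$ is taken in $W$.
\ms\nin
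{\bf Proposition~3.4.} {\it Let $s\in W$ be a nonzero Hodge class, and let $B$ be a component of $Z(s)$.
\sk\nin
{\rm (i)} $I_B$ has type $(0,0)$. Hence all Hodge loci of $s$ are defined over $k$.
\sk\nin
{\rm (ii)} If the support of $s$ has at least two elements, then $Z(s)$ is smooth of dimension two.
\sk\nin
{\rm (iii)} If the support is $\{i,j\}$ with $i\ne j$, then $I_B\subset\C w_i+\C w_j$. If it has at least three elements, then $I_B=\Q s$.}
\ms\nin
{\it Proof.} Let $0\ne\omega\in W^1$. The kernel of $u\mapsto u\omega$ is spanned by those $u_i$ with $Q(f_i,\omega)=0$, so it has dimension at most one. The same holds at all points near $x$, since they are regular. On the other hand $\dim B\ges2$, and by (1.2.1) a vector of type $(1,-1)$ in $I_B\otimes\C$ is killed by the tangent space at every smooth point of $B$. So such a vector is zero. With Proposition~(1.3) this gives (i).
\sk
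The germ $Z(s)$ is the zero set of the section of $W/F^0$ induced by $s$. Up to sign, the derivative of this section at $x$ is
$$T\to W^{-1},\qquad u_i\mapsto u_is=s_if_i.\leqno(3.4.1)$$
It is surjective if the support has at least two elements, which gives (ii).
\sk
In this case let $\mu=\sum_i\mu_iw_i\in I_B$. It is Hodge along $B$, so it is killed by the kernel of (3.4.1). Thus there is an endomorphism $L$ of $W^{-1}$ with $L(s_if_i)=\mu_if_i$ for all $i$. So the support of $\mu$ is contained in that of $s$. If the latter has at least three elements, then $L$ has three distinct eigenlines and is a scalar, so that $\mu$ is a multiple of $s$. This proves Proposition~(3.4).
\ms\nin
{\bf 3.5.~Balanced multiplications as pairs of spinors.} Let $J\in\g$ act on $V$ with $J^2=-\delta<0$. In suitable coordinates on a Cartan subalgebra, $J=\sqrt{-\delta}\,(1,1,1,1)$. On one of the half-spin representations, say $S$, its eigenvalues are $\pm2\sqrt{-\delta}$ and six zeros. Its image $\Pi\subset S$ is a nondegenerate rational plane, and $J$ spans $\bigwedge^2\Pi\subset\so(S)=\g$.
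\sk
If $J$ is Hodge, we may take the Cartan subalgebra to contain $A$ as well. Then, up to sign and order, $A=(1,-1,0,0)$ if $J$ is balanced, and $A=(1,1,0,0)$ if it is not. The weights of $\Pi_{\C}$ are $\pm\frac12(1,1,1,1)$. So $J$ is balanced if and only if $\Pi$ has type $(0,0)$.
\sk
Conversely, let $\Pi\subset S_{\pm}$ be a plane of Hodge classes with orthogonal basis $s,s'$. Put $J=2\,s\wedge s'$ and $\delta=Q(s,s)Q(s',s')>0$. Then $J$ is semisimple and has the eigenvalues listed above. So it acts on $V$ as a balanced multiplication with $J^2=-\delta$. In this situation
$$Z(J)=Z(\Pi).\leqno(3.5.1)$$
The inclusion $\supset$ is clear. Along $Z(J)$ the image $\Pi$ of $J$ is a Hodge substructure, and it keeps the type $(0,0)$ by continuity.
\sk
Let $\Lambda_0,\Lambda_+,\Lambda_-$ be the spaces of Hodge classes in $V,S_+,S_-$, and let $\Lambda$ be their direct sum. These are the spaces of invariants of the Lie algebra $\m$ of the Mumford--Tate group of $\HH_x$.
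\ms\nin
{\bf Proposition~3.6.} {\it Let $\HH_x$ be non-classical. Up to a permutation of the three representations, their restrictions to $\m_{\C}$ are given by one row of the table}
$$\begin{array}{c|ccc}
\so_8&8&8&8\\
\so_7&7+1&8&8\\
\so_6&6+1+1&4+4^*&4+4^*\\
\so_5&5+1+1+1&4+4&4+4\\
\g_2&7+1&7+1&7+1\\
\mathfrak{sl}_3&3+3^*+1+1&3+3^*+1+1&3+3^*+1+1
\end{array}$$
{\it The pointwise stabilizer of $\Lambda$ in $\Spin(V)$ is connected and has Lie algebra $\m$.}
\ms\nin
{\it Proof.} The spaces $\g^{\pm2}$ are lines, so they lie in $\m_{\C}$, and their bracket is $\C A$. The simple ideals of $\m_{\C}$ are graded, so one of them, $\n$, contains $\g^2$. It then contains $A$. The other simple ideals and the center commute with $A$, and hence lie in $\g^0\cong\mathfrak{gl}_2\oplus\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. Since $\m^{-1}\ne0$, the ideal $\n$ has rank at least two, whereas $\g^0$ has no simple subalgebra of rank at least two. So $\n$ is Galois stable. As it contains $A$, we get $\m_{\C}=\n$.
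\sk
The simple Lie algebras of rank at least two with a faithful orthogonal representation of dimension 8 are the six in the table. The representations are those displayed, together with the adjoint representation of $\mathfrak{sl}_3$. The last one cannot be $V$, because a generator of $\g^2$ has rank two on $V$, while nonzero elements of $\mathfrak{sl}_3$ have adjoint rank at least four. An orthogonal representation determines the embedding into $\so(V_{\C})$ up to ${\rm O}(V_{\C})$. So, up to triality, $\m_{\C}$ is one of the standard subalgebras $\so_j$ with $5\les j\les8$, $\g_2\subset\so_7$, or $\mathfrak{sl}_3\subset\so_6$. This gives the table.
\sk
The form $Q$ is nondegenerate on each space of Hodge classes. In the first four rows the stabilizer is therefore $\Spin_j$. In the fifth row it lies in the stabilizer in $\Spin_7$ of a non-isotropic spinor, which is $G_2$. In the last row it lies in the stabilizer in $\Spin_6={\rm SL}_4$ of a vector and a covector with nonzero pairing, which is ${\rm SL}_3$. Its Lie algebra always contains $\m$, so these inclusions are equalities. This proves Proposition~(3.6).
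\ms\nin
{\bf 3.7.~Proof of Theorem~2.} By Proposition~(3.4)(i) and Lemma~(1.4), the Hodge loci of any finite subset of $\Lambda_0\cup\Lambda_+\cup\Lambda_-$ are defined over $k$. Together with (3.5.1) this proves (i).
\sk
All Hodge tensors of $\HH_x$ remain Hodge at a nearby point $y$ if and only if the grading element $A_y$ lies in $\m_{\C}$. If $\HH_x$ is non-classical, Proposition~(3.6) shows that this holds if and only if $A_y$ kills $\Lambda$. So the locus in (ii) is $Z(\Lambda)$, and (ii) follows.
\sk
For (iii) we use Green's density argument \cite[\S5]{CHM}; see \cite{KU} for general results of this kind. For $s,s'\in S_+^0$ consider the map
$$T\to S_+^{-1}\oplus S_+^{-1},\qquad u\mapsto(us,us').$$
By (3.4.1) it is bijective for $s=w_1+w_2$ and $s'=w_3+w_4$. Bijectivity is a Zariski open condition, so it also holds for some pair of real vectors. Let $\Pi_0$ be the real plane they span. By the implicit function theorem, every real plane $\Pi$ close to $\Pi_0$ lies in $F^0_y$ for a unique point $y$ near $x$, and $y$ tends to $x$ as $\Pi$ tends to $\Pi_0$.
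\sk
The space $S_+$ is hyperbolic, so it contains a rational plane of discriminant $\delta$ which is definite of the same sign as $\Pi_0$. The group ${\rm O}(S_+)(\Q)$ is dense in ${\rm O}(S_+)(\R)$, since both are generated by reflections. By Witt's theorem there are therefore rational planes of discriminant $\delta$ arbitrarily close to $\Pi_0$. By (3.5), applied at $y$, each of them gives a balanced multiplication with $Z(J)=\{y\}$, and a rational multiple of it has square $-\delta$. This completes the proof of Theorem~2.
\bs\bs
\vbox{\centerline{\bf 4. Absolute Hodge classes and elliptic surfaces}
\bs\nin
We keep the notation of Section~3.}
\ms\nin
{\bf 4.1.~Proof of Theorem~3.} The intersection form and the determinant are motivated, so $G_x\subset\SO(V)$. Let $g\in\Spin(V)(\C)$ lie over a point of $G_x(\C)$. By (1.5.1) it normalizes every $\hh_B$. Hence it preserves the invariants of $\hh_B$ in $S_+$ and in $S_-$. In other words, $g$ preserves the spaces $I_B$ of Proposition~(3.4), although we have not attached motives to $S_{\pm}$.
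\sk
Let $\Pi\subset\Lambda_{\pm}$ be a subspace of dimension at least two. We distinguish two cases.
\sk
(a) The support of some element of $\Pi$ has at least three elements. This then holds on a Zariski open subset of $\Pi$. By Proposition~(3.4)(iii), every $s$ in this subset is an eigenvector of $g$. So $g$ acts on $\Pi$ by a scalar, which is $\pm1$ because $g$ is an isometry.
\sk
(b) Otherwise $\Pi_{\C}=\C w_i+\C w_j$. For $s$ in a Zariski open subset of $\Pi$, the germ $B=Z(s)$ has dimension two and $s\in I_B\subset\Pi$. So $g$ preserves $\Pi_{\C}$. If moreover $\dim Z(\Pi)<2$, then $I_B\ne\Pi$. Thus $I_B=\Q s$, and again $g$ acts on $\Pi$ by $\pm1$.
\sk
Now let $J$ be a balanced multiplication, and let $\Pi$ be its plane. In both cases $g$ preserves the line $\bigwedge^2\Pi_{\C}=\C J$. So $J$ spans a submotive, and it is absolute Hodge by (1.5.2). If $\dim Z(J)<2$, then $g$ fixes $J$, so that $J$ is motivated. This proves (i).
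\sk
Let $\HH_x$ be non-classical, and write $V=\Lambda_0\oplus V'$ orthogonally. The classes in $\Lambda_0$ are algebraic by the Lefschetz $(1,1)$ theorem. So it suffices to consider the Hodge endomorphisms of $V'$. By the table in Proposition~(3.6), they form an algebra of dimension 1, 2 or 4. The dimension is 2 when $V'_{\C}$ is $4+4^*$ or $3+3^*$. Then one of $\Lambda_{\pm}$ is a plane, and the algebra is spanned by 1 and the restriction of its multiplication $J$. The dimension is 4 when $V'_{\C}$ is $4+4$. Then $V'=V$, one of $\Lambda_{\pm}$ has dimension three, and the algebra is spanned by 1 and three balanced multiplications. So the first assertion of (ii) follows from (i).
\sk
Assume finally that $\dim Z(J)<2$ for all $J$. Then $g$ acts on each of $\Lambda_{\pm}$ by a sign. This was shown above if the dimension is at least two. If the dimension is one, then $\Lambda_{\pm}=I_B$ by Proposition~(3.4)(i). The element $g$ also fixes $\Lambda_0$ pointwise. If $\Lambda_+$ and $\Lambda_-$ are both nonzero, then $\Lambda_0\ne0$ by the table. Clifford multiplication by a nonzero element of $\Lambda_0$ maps $\Lambda_+$ isomorphically to $\Lambda_-$ and commutes with $g$, so the two signs agree.
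\sk
The nontrivial element of the kernel of $\Spin(V)\to\SO(V)$ acts by $-1$ on $S_+$ and $S_-$. After multiplying $g$ by it if necessary, we may assume that $g$ fixes $\Lambda$ pointwise. By Proposition~(3.6), the image of $g$ lies in the Mumford--Tate group. So $G_x$ fixes all Hodge tensors, and Theorem~3 follows.
\ms\nin
{\bf 4.2.~Proof of Corollary~2.} We check the hypotheses of Theorems~2 and 3, with $k=\QQ$, at every point of $X$.
\sk
{\it The lattice.} The surface $Y_R$ has fibers of type ${\rm II}^*$ over $0,1,\infty$, and fibers of type ${\rm I}_1$ over the six zeros of $R^2-4$. Its Euler number is 36. So $p_g=2$, $b_1=0$ and $b_2=34$. The Weierstrass models have three singular points of type $E_8$, and resolving them gives a smooth projective family over $X$. The zero section and the components of the fibers span a unimodular lattice of signature $(1,25)$. Hence $\HH_R$ is unimodular of signature $(4,4)$. It is therefore hyperbolic over $\Q$, and its Hodge numbers are $(2,4,2)$.
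\sk
{\it The determinant.} Our family is part of the irreducible family of surfaces $y^2=x^3+ax+R(t)$ whose Weierstrass models have only these three singular points. The general member with $a=0$ belongs to it. This member is rationally dominated by the product of the curves $v^6=R(t)$ and $y^2=x^3+1$. So its motive comes from abelian varieties, and its determinant class is motivated. On a cover of degree at most two the determinant class is monodromy invariant. By (1.5) it is then motivated for all members.
\sk
{\it Regularity.} We show that the zeros of the quartic correspond to the critical points $t_1,\dots,t_4$ of $R$. This is an instance of the relation between the infinitesimal period map of an elliptic surface and the ramification of its classifying map, compare \cite{ShB}. We give a direct argument.
\sk
Let ${\mathbf L}$ be the local system formed by $H^1$ of the curves $y^2=x^3-3x+u$ for $u\ne\pm2$, with its pairing $\langle\ ,\ \rangle$. Let $e(u)$ be the class of $dx/y$, and $e'$ its covariant derivative. The Wronskian $\langle e,e'\rangle$ is a nonzero constant times $(u^2-4)^{-1}$. Up to the twist, $\HH_R\otimes\Q$ is the parabolic cohomology of $R^*{\mathbf L}$ with its cup product, see \cite{CZ}. The holomorphic 2-forms are the classes
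$$\omega=\eta\,e(R),\qquad\eta\in\C\,\frac{dt}{t}+\C\,\frac{dt}{t-1}.$$
For each $i$ there is a unique line of forms $\eta$ vanishing at $t_i$, and these four lines are distinct.
\sk
The tangent space $T$ consists of the rational functions with at most simple poles at $0,1,\infty$ and no other poles. It has a basis $\rho_1,\dots,\rho_4$ with $\rho_i(t_j)=\delta_{ij}$. Fix $i$, and put $\varphi=\rho_i\eta/dR$. This function is holomorphic on $\PP^1$, apart from a simple pole at $t_i$ when $\eta(t_i)\ne0$. The derivative of $\omega$ in the direction $\rho_i$ is represented by
$$\rho_i\eta\,e'(R)=d\bigl(\varphi\,e(R)\bigr)-\xi,\qquad\xi:=d\varphi\cdot e(R).$$
If $\eta(t_i)=0$, then $\varphi$ is constant and the derivative vanishes.
\sk
Suppose $\eta(t_i)\ne0$. Up to a nonzero constant, the self-intersection of the derivative is the sum of the residues of $\langle\int\xi,\xi\rangle$, where $\int\xi$ is a local primitive. The singular fibers contribute nothing, since there $d\varphi$ is holomorphic and the periods of $e$ grow at most logarithmically. At $t_i$ choose a coordinate $z$ with $R=R(t_i)+z^2$. In a flat frame we have $e(R)=e_0+z^2e_1+O(z^4)$ with $\langle e_0,e_1\rangle\ne0$. Write $\varphi=cz^{-1}+c'+c''z+O(z^2)$ with $c\ne0$, and put $v=c''e_0-ce_1$. Then
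$$\xi=\bigl(-cz^{-2}e_0+v+O(z)\bigr)dz,\qquad\textstyle\int\xi=cz^{-1}e_0+zv+O(z^2).$$
The residue is $-2c^2\langle e_0,e_1\rangle\ne0$. The derivative lies in $F^0$, and $Q(F^1,F^0)=0$. So its component of type $(0,0)$ is non-isotropic.
\sk
It follows that $\rho_i$ acts as $f_i\wedge w_i$, with the $f_i$ pairwise independent and the $w_i$ non-isotropic. By (3.2.1) the $w_i$ are orthogonal. Lemma~(3.2) now shows that every point of $X$ is regular.
\sk
The cohomology of $Y_R$ is the sum of $\HH_R$ and of algebraic classes. So Corollary~2 follows from Theorems~2 and 3.
\ms\nin
{\bf Remarks~4.3.} (i) A variation as in Theorem~2 has generic Mumford--Tate group $\SO(V)$, so it is not of Shimura type. To see this, let $x$ be regular and Hodge generic. Then $T\subset\m^{-1}$. Suppose $\m^{-2}=0$. Then $\m^{-1}$ is isotropic for the symplectic form $\g^{-1}\times\g^{-1}\to\g^{-2}$, hence equals $T$. By Lemma~(3.2), the stabilizer of $T$ in $\g^0$ preserves the lines $\C f_i$ and $\C w_i$, and so equals $\C A$. Thus $\m$ would be reductive of rank one and dimension nine, which is impossible. So $\HH_x$ is non-classical. By (3.4.1) no nonzero class is Hodge on all of $X$. Hence $\Lambda=0$, and Proposition~(3.6) gives $\m=\g$.
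\sk
(ii) The Zilber--Pink conjecture predicts that the points of Theorem~2(iii), outside a proper closed subset, have a form of ${\rm SU}(2,2)$ as Mumford--Tate group. We do not prove this. Theorems~2(i) and 3(i) hold whatever this group is.
\sk
(iii) The method needs positive-dimensional Hodge loci through the point. It gives nothing for an isolated Hodge locus of a single class when $\dim X=p$. In Theorem~2 it gives nothing for a special point with $\Lambda=0$, such as a point where $\HH_x$ merely splits into two Hodge structures of K3 type. It also gives nothing for balanced multiplications with Hodge numbers $(2,2m,2)$ and $2m$ moduli when $m\ges3$. Their loci still have expected dimension zero. The case $m=14$, that of all Jacobian elliptic surfaces over $\PP^1$ with $p_g=2$, seems to be a natural test of the Hodge conjecture.

\end{document}
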